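# A stable homotopy type for the sl(N) homology of every link

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jones, Lobb and Schütz attached an $\mathfrak{sl}_N$ stable homotopy type to each matched link diagram. They asked for a construction that applies to all links and is invariant under Reidemeister moves. We give one for every $N\ge2$, over the sphere spectrum and with no prime inverted. The main step is a lift of the graded 2-category of singular Soergel bimodules to the sphere spectrum.

## 1. Results

Write $KR_N^{i,j}(L)$ for the integral $\mathfrak{sl}_N$ homology of Queffelec–Rose [QR]. Its complexification is Khovanov–Rozansky homology [KR]. The best previous stable homotopy refinements known to me are these.

- For $N=2$, Lipshitz and Sarkar [LS] constructed an invariant spectrum for every link.
- For $N\ge3$, Jones, Lobb and Schütz [JLS] constructed a spectrum for each *matched diagram*. They identified its complex cohomology and left invariance open.
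- Hu, Kriz and Somberg [HKS] constructed an $\mathfrak{sl}_N$ homotopy type of links under a *large prime* hypothesis.
- Kitchloo [Ki] constructed filtered spectra for which link homology is a page of a spectral sequence, rather than the cohomology.

**Theorem A.** Let $N\ge2$. To every oriented link diagram one can assign a finite spectrum $\mathcal X_N=\bigvee_j\mathcal X_N^j$ with the following properties.

(a) The homotopy type of $\mathcal X_N^j$ depends only on the link $L$.

(b) $H^i(\mathcal X^j_N(L);\mathbb Z)\cong KR_N^{i,j}(L)$.

(c) A movie of a link cobordism from $L_0$ to $L_1$ gives a map $\mathcal X_N(L_1)\to\mathcal X_N(L_0)$ inducing the usual map on $KR_N$. Thus the Steenrod algebra acts on $KR_N(-;\mathbb F_p)$ and commutes with cobordism maps, for every prime $p$.

(d) $\mathcal X_N(L\sqcup L')\simeq\mathcal X_N(L)\wedge\mathcal X_N(L')$. The spectrum $\mathcal X_N^j$ of the reversed mirror of $L$ is Spanier–Whitehead dual to $\mathcal X_N^{-j}(L)$.

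(e) For every prime $p<N$ and all large $m$, the operation $\mathcal P^1$ (meaning $\mathrm{Sq}^2$ if $p=2$) is nonzero for the torus link $T(p+1,m)$. For every $N\ge 2$, some $\mathcal X_N(L)$ is not a wedge of Moore spectra.

**Theorem B.** The graded 2-category of singular Soergel bimodules for $GL_n$ over $\mathbb Z$ lifts to the sphere spectrum $\mathbb S$, in the sense of §4.

I do not prove that $\mathcal X_N$ agrees with the spectra of [LS] or [JLS], nor that the maps in (c) are independent of the movie.

**Strategy.** Once the polynomial variables are inverted, sheaves of spectra on $U(n)$ lift Soergel bimodules (§5). Link homology, however, lives where the variables vanish. We compute the deformation complex of the Soergel 2-category (§§3–4). We then show that the obstructions to extending the lift across the coordinate hyperplanes lie in negative weights, so they vanish for graded lifts (§6). Sections 7–8 deduce Theorem A.

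## 2. Soergel bimodules

We use ∞-categories [HA]. Hom denotes the graded mapping spectrum or complex. The internal grading, half the quantum degree, is called *weight*. For an additive category $\mathcal C$, let $K(\mathcal C)$ be its idempotent-complete stable envelope and $\widehat{\mathcal C}$ the ind-completion of $K(\mathcal C)$.

Let $R=\mathbb Z[x_1,\dots,x_n]$, with each $x_i$ of weight 1, and let $W=S_n$. A composition $\lambda$ of $n$ has a Young subgroup $W_\lambda$ with invariant ring $R^\lambda$. Let $\delta_\lambda$ be the product of the positive roots $x_i-x_j$ of $W_\lambda$. Its weight is $\ell(\lambda)=\sum\binom{\lambda_i}2$.

The 2-category $H=H(n)$ has the compositions as objects. Its 1-morphisms are generated by induction bimodules (splits) and restriction bimodules (merges) under composition, sums, shifts and retracts. Its 2-morphisms are bimodule maps.

Put $o=(1^n)$, and let $H^\circ$ be the full sub-2-category on $o$. Write $s_\lambda:\lambda\to o$ for the split and $m_\lambda:o\to\lambda$ for the merge. Put $B_\lambda=s_\lambda m_\lambda=R\otimes_{R^\lambda}R$. For a simple reflection $s$, let $\varepsilon_s:B_s\to1$ be multiplication and $T_s=\mathrm{Cone}(\varepsilon_s)$.

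We use the following standard facts over $\mathbb Z$.

**(S1)** Hom groups are projective over $R^W$. The extensions of invariant rings are Frobenius, with Demazure operators as traces. So splits and merges are biadjoint up to shift, and the double adjoint is a shift, compatibly with composition. Also $m_\lambda s_\lambda$ is a sum of $|W_\lambda|$ shifts of $1_\lambda$.

**(S2)** [EK, Ab, ARV] The $B_s$ generate $H^\circ$. Maps between words in them are generated by $R$, the one-colour morphisms and the two-colour vertices. The $T_s$ are invertible and satisfy the braid relations. The resulting $T_w$ generate $K(H^\circ)$, and $\mathrm{Hom}(T_u,T_v)=0$ unless $u\le v$. For $s\in W_\lambda$, $m_\lambda T_s\simeq m_\lambda$ and $T_ss_\lambda\simeq s_\lambda$ up to shifts in both gradings.

**(S3)** [KL, QR] Categorified quantum $\mathfrak{gl}_m$ maps to $H$, after zero entries of weights are deleted. For $m\ge n$, every 1-morphism is a retract of a sum of shifted words in the $E_i,F_i$. Splits slide through Rickard complexes, up to shifts.

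Let $\lambda^+$ be the decreasing rearrangement of $\lambda$, and let $\unrhd$ be dominance order.

**Lemma 2.1.**

1. $1_\lambda$ is a retract of a 1-morphism factoring through $\lambda^+$.
2. Every 1-morphism $\lambda\to\mu$ is a retract of a sum of 1-morphisms, each factoring through some $\kappa$ with $\kappa^+\unrhd\lambda^+,\mu^+$.
3. If $\lambda=\mu$ is a partition, each summand in (2) can be taken either to be a shift of $1_\lambda$ or to have $\kappa^+\rhd\lambda$.

*Proof.* If $d=\lambda_{i+1}-\lambda_i>0$, the square-switch relation makes $1_\lambda$ a summand of $F_i^{(d)}E_i^{(d)}1_\lambda$. This gives (1), and reduces (2) to partitions.

Each $E_iF_j$ is a retract of the sum of $F_jE_i$ and shifts of the identity. So we need only consider words in which all the $E$'s act first. The middle weight $\kappa$ of such a word exceeds both $\lambda$ and $\mu$ by nonnegative sums of positive roots. If $\kappa=\lambda=\mu$, the word is empty. ∎

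**Cuts.** A subset $I\subset\{0,\dots,n-1\}$ divides $\{1,\dots,n\}$ into blocks, by cutting after each $i\in I$. Let $W_I$ be the Young subgroup of these blocks. Obtain $R_I$ from $R$ by inverting the $x_j$ with $j>\min I$, where $\min\emptyset=n$. Grade $R_I$ by $\Gamma_I=\mathbb Z^{\{\text{blocks}\}}$, recording the degree in each block.

Define $H_I$ as above from $(W_I,R_I)$. It is a tensor product of one 2-category for each block. Thus $H_\emptyset=H$, and all variables are invertible exactly when $0\in I$. The facts above apply block by block.

## 3. The derived centre

In this section $H,R,W$ stand for $H_I,R_I,W_I$.

Let $\mathcal Z$ be the centre of $\widehat H$. Its objects are families $X_\lambda\in\widehat H(\lambda,\lambda)$ with coherent equivalences $YX_\lambda\simeq X_\mu Y$ for $Y:\lambda\to\mu$. Put
$$\mathfrak z(H)=\mathrm{End}_{\mathcal Z}(1).$$
This is the totalization of the complexes of natural endomorphisms of the $r$-fold composition functors, $r\ge0$. It is therefore functorial for localization, and for restriction to sub-2-categories that are full on 2-morphisms. Write $\mathfrak z(R)$ for its value on the sub-2-category generated by $1_o$.

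Since $H$ has adjoints, the usual description of the centre of a rigid category applies (see [GKRV, GHW]). The functors $X\mapsto X_\mu$ are jointly conservative and preserve colimits. They have left adjoints $\mathsf L_\mu$, given by derived coends
$$(\mathsf L_\mu X)_\lambda=\int^{Y\in H(\lambda,\mu)}Y^LXY. \tag{3.1}$$
Here $Y^L$ is the left adjoint of $Y$, and the monad structure comes from composing the $Y$'s. By (S1), $\mathsf L(XY)\simeq\mathsf L(YX)$ up to shift.

By (3.1), $\mathrm{Hom}(\mathsf L1_\lambda,\mathsf L1_\mu)=\int^Y\mathrm{Hom}(Y^{LL},Y)$. So there are shifts $e_\lambda$ of the $\mathsf L1_\lambda$, with $e_o=\mathsf L1_o$, such that
$$\mathcal A(\lambda,\mu):=\mathrm{Hom}(e_\lambda,e_\mu)$$
is the Hochschild chain complex of $H(\lambda,\mu)$. Composition in $\mathcal A$ is induced by composition of 1-morphisms.

**Lemma 3.1.** The restriction $\mathfrak z(H)\to\mathfrak z(H^\circ)$ is an equivalence.

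*Proof.* The functor $X\mapsto X_o$ is conservative, because $X_\lambda$ is a retract of $m_\lambda X_os_\lambda$. So both centres are monadic over $\widehat H(o,o)$. By (3.1) the monads agree. ∎

The next lemma is a form of annular evaluation [QR2].

**Lemma 3.2.** For $X\in H(\lambda,\lambda)$, the object $\mathsf LX$ is a retract of a sum of shifts of objects $e_\kappa$, where $\kappa\unrhd\lambda^+$ is a partition.

*Proof.* Use downward induction on $\lambda^+$. Lemma 2.1(1) and $\mathsf L(XY)\simeq\mathsf L(YX)$ reduce to $\lambda=\lambda^+$. Then apply Lemma 2.1(3) and the same relation. ∎

So the $e_\lambda$ are compact generators of $\mathcal Z$, and
$$\mathfrak z(H)=\mathrm{RHom}_{\mathcal A}(M,M),\qquad M(\lambda)=\mathrm{Hom}(e_\lambda,1).$$
Each $M(\lambda)$ is a shift of $R^\lambda$, in homological degree 0.

Let $A=H_*\mathcal A$, and let $\Omega=\Omega^*_{R/\mathbb Z}=HH_*(R)$. We have $HH_*(R^\lambda)=\Omega^*_{R^\lambda}=\Omega^{W_\lambda}$. Indeed, the last two are reflexive over $R^\lambda$, so it suffices to compare them in codimension one. There the covering is either étale, or we are in characteristic zero and Solomon's theorem on invariant forms applies.

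**Lemma 3.3.** As a graded category,
$$A(\lambda,\mu)\cong\mathrm{Hom}_{\Omega\rtimes W}\big(\Omega[W/W_\mu],\Omega[W/W_\lambda]\big).$$

The case $\lambda=\mu=o$, in characteristic zero, is in [GHW].

*Proof.* Let $w$ run over the minimal representatives of $W_\mu\backslash W/W_\lambda$, and put $X_w=m_\mu T_ws_\lambda$. By (S1) and (S2) these generate $K(H(\lambda,\mu))$. Up to weight shift,
$$\mathrm{Hom}(X_w,X_{w'})=\mathrm{Hom}(B_\mu T_wB_\lambda,T_{w'}).$$
The object $B_\mu T_wB_\lambda$ is built from the $T_u$ with $u\in W_\mu wW_\lambda$. So this Hom vanishes unless $w\le w'$.

Put $W_\nu=W_\lambda\cap w^{-1}W_\mu w$ and $W_{\nu'}=wW_\nu w^{-1}$. The fibre of $B_\lambda\to B_\nu$ is left orthogonal to the $T_y$ with $y\in W_\nu$, since both objects corepresent the forgetful functor on $R^\nu$-linear bimodules. So the fibre is built from the $T_y$ with $y\in W_\lambda\setminus W_\nu$. For such $y$ we have $w\notin W_\mu wy$, hence $\mathrm{Hom}(B_\mu T_{wy},T_w)=0$. Since $T_wB_\nu\simeq B_{\nu'}T_w$, up to shift
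$$\mathrm{End}(X_w)=\mathrm{Hom}(B_\mu B_{\nu'},1).$$
This is a free $R$-module of rank $|W_\nu|$ in homological degree 0.

Now slide $s_\nu$ through $T_w$. This writes $X_w$ as a sum of $|W_\nu|$ weight shifts of one object $G_w$. That object is the composite of the split $\lambda\to\nu$, a Rickard complex $\nu\to\nu'$, and the merge $\nu'\to\mu$.

So $\mathrm{End}(G_w)$ lies in degree 0, and is projective over $R^W$ of the same rank as $R^\nu$. As a complex of bimodules, $G_w$ is quasi-isomorphic to a shift of $R^\nu$ twisted by $w$. Evaluation at $1\in R^\nu$ therefore splits the natural map $R^\nu\to\mathrm{End}(G_w)$. Comparing ranks, this map is an isomorphism.

Hochschild homology is additive for semiorthogonal decompositions, so $A(\lambda,\mu)=\bigoplus_w\Omega^{W_\nu}$.

To find the composition, let $H$ act on the categories $\mathrm{Perf}(R^\lambda)$. Then $A$ acts on their Hochschild homologies $\Omega^{W_\lambda}$. A class $\alpha$ in the summand for $w$ acts by
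$$\beta\mapsto\pm\sum_{u\in W_\mu/W_{\nu'}}uw(\alpha\beta).$$
This formula for the transfer holds on the étale locus, and hence everywhere by torsion-freeness. The action is faithful, by linear independence of field automorphisms. The category on the right of the lemma also acts faithfully on the $\Omega^{W_\lambda}$, by the same operators. ∎

Thus every $\Omega\rtimes W$-module $Q$ gives an $A$-module $Q^\bullet:\lambda\mapsto Q^{W_\lambda}$. It is projective when $Q=\Omega[W/W_\mu]$. We regard $R$ as the quotient $\Omega/\Omega^{>0}$.

**Lemma 3.4.** $M\cong\mathrm{Hom}_{R^W}(R^\bullet,\Omega^n_{R^W})$ up to an overall shift. In particular $M(\lambda)=\delta_\lambda R^\lambda$ as a graded group.

*Proof.* Both modules are torsion-free and lie in homological degree 0. Rationally, the degree-0 part of $A$ is generated by $R$ and the classes of the $s_\lambda$ and $m_\lambda$.

The class of $Y$ acts on $M$ by inserting an element into the bubble $1\to Y^LY\to1$. For $s_\lambda$ this gives the Demazure operator $R\to R^\lambda$. For $m_\lambda$ it gives multiplication by $\delta_\lambda$. These are the trace and pullback maps of top forms, under
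$$\mathrm{Hom}_{R^W}(R^\lambda,\Omega^n_{R^W})=\Omega^n_{R^\lambda}=\delta_\lambda R^\lambda\,dx_1\cdots dx_n.\qquad∎$$

We have $H^*\mathfrak z(R)=\mathrm{Ext}_\Omega(R,R)=R[\partial_1,\dots,\partial_n]$. Here $\partial_i$ has cohomological degree 2 and weight opposite to that of $x_i$.

**Theorem 3.5.** Restriction identifies $H^*\mathfrak z(H)$ with $R[\partial_1,\dots,\partial_n]^W$.

(Compare the calculation of functions on the commuting stack in [LNY].)

*Proof.* Restriction to the sub-2-category generated by $1_o$ replaces (3.1) by the coend over that subcategory. On modules it is therefore restriction of scalars along the map from the Hochschild complex of $R$ to $\mathcal A(o,o)$. By Lemma 3.4 and duality over $R^W$, the induced map on the $E_2$-pages of the Ext spectral sequences is
$$\mathrm{Ext}_A(R^\bullet,R^\bullet)\to\mathrm{Ext}_\Omega(R,R).$$

Resolve $R$ by $Q=\Omega\langle\eta_1,\dots,\eta_n\rangle$, with divided powers and differential $\eta_i^{(m)}\mapsto dx_i\,\eta_i^{(m-1)}$. The group $W$ permutes the monomials in the $\eta_i$. So each term of $Q^\bullet$ is projective.

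We check that $Q^\bullet$ resolves $R^\bullet$. The complex $Q$ is a tensor product of one-variable complexes. Each of these is a sum of its homology and of complexes $\mathbb Zu\xrightarrow{\cong}\mathbb Zv$, with $u$ even and $v$ odd in total degree. For $r\geq 1$, the $S_r$-invariants in the $r$-th tensor power of such a complex have basis $u^{\otimes r}$ and $d(u^{\otimes r})$. So they are acyclic, and each $Q^{W_\lambda}$ resolves $R^\lambda$.

Therefore $\mathrm{Ext}_A(R^\bullet,R^\bullet)=\mathrm{Hom}_{\Omega\rtimes W}(Q,R)=R[\partial]^W$, and the map to $R[\partial]$ is the inclusion. In both spectral sequences $\mathrm{Ext}^r$ lies in total degree $2r$. So they converge and collapse, with no extension problems. ∎

## 4. Lifts

Let $\Lambda$ be a connective $E_\infty$-ring with $\pi_0\Lambda=\mathbb Z$. Consider small idempotent-complete additive ∞-categories that are tensored over finitely generated projective $\Gamma$-graded $\Lambda$-modules. A *$\Gamma$-graded 2-category over $\Lambda$* is an ∞-category enriched in these [GH].

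Let $H$ be an ordinary such 2-category over $\mathbb Z$, with free Hom groups. A *lift* of $H$ is a graded 2-category $C$ over $\Lambda$ together with an equivalence $C\otimes_\Lambda\mathbb Z\simeq H$. Its spectra of 2-morphisms are then free $\Lambda$-modules, and its homotopy 2-category is $H$. Let $\mathrm{Def}_H(\Lambda)$ be the space of lifts. Lifts of individual objects are not part of the data.

Suppose we are given lifts $C,C'$ over $\mathbb S$ and a 2-functor $\phi:H\to H'$. Let $\mathrm{Def}_\phi(\Lambda)$ be the space of 2-functors $C_\Lambda\to C'_\Lambda$ lifting $\phi$. Let $\mathfrak z(\phi)$ be the endomorphism complex of the identity transformation of $\phi$.

**Lemma 4.1.** These functors of $\Lambda$ preserve pullback squares and limits of Postnikov towers. For a finite abelian group $G$ and $j\ge1$, there are natural equivalences
$$\mathrm{Def}_H(\mathbb Z\oplus G[j])\simeq\Omega^\infty\big(\mathfrak z(H)_0\otimes G[j+3]\big),$$
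$$\mathrm{Def}_\phi(\mathbb Z\oplus G[j])\simeq\Omega^\infty\big(\mathfrak z(\phi)_0\otimes G[j+2]\big).$$
The subscript denotes weight zero.

*Proof.* Given compatible lifts, take their limit. By patching for projective modules, its spectra of 2-morphisms are free over the limit ring and have the prescribed base changes. All comparison functors are equivalences on homotopy 2-categories. So taking the limit is inverse to base change. The statement for functors follows.

For the formulas we use Lurie's looping argument [DAG, §5.3]. Preservation of pullbacks gives
$$\mathrm{Def}_H(\mathbb Z\oplus G[j])\simeq\Omega^3\mathrm{Def}_H(\mathbb Z\oplus G[j+3]).$$
Loops in the space of 2-categories are autoequivalences. Double loops are invertible objects of the centre, and triple loops are automorphisms of its unit. The automorphisms that reduce to the identity over $\mathbb Z$ form the space stated. For $\phi$, loop twice. ∎

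**Corollary 4.2.** Consider a cube of such functors induced by restrictions and localizations. If the corresponding cube of complexes $\mathfrak z_0$ is cartesian, so is the cube of spaces of lifts over $\mathbb S$.

*Proof.* For $k\geq 1$, the ring $\tau_{\le k}\mathbb S$ is a pullback of $\tau_{\le k-1}\mathbb S\to\mathbb Z\oplus(\pi_k\mathbb S)[k+1]\leftarrow\mathbb Z$ [HA, §7.4.1]. Induct on $k$ and pass to the limit. ∎

From now on, lifts are over $\mathbb S$. For $I\subset J$, let $D(I,J)$ be the space of lifts of $H_J$, regraded along $\Gamma_J\to\Gamma_I$. It is contravariant in $I$, by regrading.

It is covariant in $J$. To enlarge $J$, pass to the parabolic sub-2-category and invert $e=\prod_{j>\min J}x_j$. Since $e$ is central on homotopy groups, the cones of $e$ generate a two-sided ideal. The quotient by this ideal has the localized homotopy groups. These operations, followed by idempotent completion, are defined by universal properties, so they are coherently functorial.

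Let $\mathcal U$ be an upward-closed family of subsets. A *system on $\mathcal U$* is a point of the limit of the $D(I,J)$ over all pairs $I\subset J$ in $\mathcal U$. It consists of lifts $C_I$ of the $H_I$, with coherent identifications of the localized restriction of $C_I$ with the regraded $C_J$.

By Lemma 3.1 and Corollary 4.2, systems for the $H_I$ are equivalent to systems for the $H_I^\circ$.

## 5. Lifting with the variables inverted

We first record a rigidity statement.

**Lemma 5.1.** Let $k$ be a domain, and consider the category of words in the $B_s$ over $k[x_1^{\pm1},\dots,x_n^{\pm1}]$. A monoidal automorphism $\sigma$ that fixes the objects, $\mathrm{End}(1)$ and the $\varepsilon_s$ is the identity.

*Proof.* We may compare maps after inverting the roots. Then $B_s=1\oplus\rho_s$, where $\rho_s$ is the standard bimodule.

The automorphism fixes $\mathrm{End}(B_s)$, which is generated by left and right multiplications. It fixes the generator $1\to B_s$, whose composite with $\varepsilon_s$ is the root.

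It multiplies the cap $B_sB_s\to1$ by a unit of $\mathrm{End}(B_s)$. This is a pair $(u_e,u_s)$ of units of the Laurent ring, congruent modulo the root. Composing with $1\to B_s$ gives $u_e=1$, so $u_s$ is a power of $x_i/x_{i+1}$. The two ways of applying the cap to $\rho_s\rho_s\rho_s$ agree, so $u_s$ is $s$-invariant. Hence $u_s=1$, and $\sigma$ fixes all one-colour morphisms.

A two-colour vertex factors through $R\otimes_{R^{s,t}}R$, so $\sigma$ multiplies it by a unit $(u_w)_{w\in\langle s,t\rangle}$ of that ring. Its composites with a dot are expressible by one-colour morphisms. So $u_w=1$ unless $w$ is the longest element. The remaining component is congruent to 1 modulo two independent roots, so it is also 1. ∎

**Proposition 5.2.** There is a system on $\{I:0\in I\}$. For these systems, the part on which a further fixed cut is present is the tensor product of the systems for the two sides of that cut.

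*Proof.* Let $U_I\subset U(n)$ be the block diagonal subgroup, so that $\pi_1U_I=\Gamma_I$. Stratify it by the preimages of the Schubert cells. Let $\mathcal S_I$ be the category of sheaves of spectra on the universal cover of $U_I$ that are locally constant on the preimage of each stratum.

Proper-support pushforward along multiplication makes all sheaves on this cover a monoidal category [Vo]. It is $\Gamma_I$-graded by the central deck transformations. The subcategory $\mathcal S_I$ is closed under convolution, because the Iwasawa decomposition makes the convolution diagram Borel-equivariant. Its unit is the shifted universal local system on the preimage of the diagonal torus. Thus $\mathrm{End}(1)=\mathbb S[\mathbb Z^n]$, graded as $R_I$ is. The inclusions $U_J\subset U_I$ give coherent monoidal functors, which are fully faithful after regrading.

Let $\Delta_w$ be the extension by zero of the universal local system on the stratum of $w$, with the perverse shift. The functor $\mathrm{Hom}(\Delta_w,-)$ is a finite limit of shifted stalk functors. So it commutes with $\otimes\mathbb Z$ and preserves boundedness below. Convolutions of the $\Delta_w$ have stalks that are perfect over $\mathbb S[\mathbb Z^n]$, so they lie in the thick subcategory generated by the $\Delta_w$.

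After tensoring with $\mathbb Z$ and forgetting the grading, this thick subcategory is the universal monodromic Hecke category. We use the following theorem of Taylor [Ta] and Eberhardt–Eteve [EE], in the integral form stated in [EE, §1.5].

> The universal monodromic Hecke category is monoidally equivalent to the category of bounded complexes of Soergel bimodules over $\mathbb Z[x_1^{\pm1},\dots,x_n^{\pm1}]$. The equivalence respects monodromy and takes the tilting sheaf of $s$ to $B_s$.

That tilting sheaf is the fibre of a generator of $\mathrm{Hom}(1,\Delta_s[1])=R_I/(x_i-x_{i+1})$. A generator of a free rank-one graded module over a graded domain is homogeneous. After a shift it has weight zero, and by the Hurewicz theorem it lifts to $\mathbb S$. Let $\Xi_s\to1$ be the fibre of the lift. We make this choice once for $U(2)$ and transport it by block inclusions.

Let $C_I^\circ\subset\mathcal S_I$ be generated by the $\Xi_s$ under convolution, sums, weight shifts and retracts. Its mapping spectra are bounded below, with free homology concentrated in degree 0. So they are free $\mathbb S$-modules.

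Normalize the quoted equivalence so that $\Xi_s\to1$ goes to $\varepsilon_s$, and restrict it to each $I$. The category of words in the $B_s$, $s\in W_I$, now has a geometric and an algebraic $\Gamma_I$-grading. Each grading defines an automorphism over $k=\mathbb Z[\Gamma_I]$, which multiplies a homogeneous map by its degree. By Lemma 5.1 the two automorphisms agree, so the gradings agree.

Hence the $C^\circ_I$ form a system for the $H_I^\circ$. It extends uniquely to a system for the $H_I$.

For the last assertion, use external products of sheaves. They are compatible with the identifications over $\mathbb Z$ by Lemma 5.1, and with the extensions to the $H_I$ by uniqueness. ∎

## 6. Lifting with polynomial variables

**Lemma 6.1.** Suppose $0\notin I$. The total fibre of the cube $J\mapsto\mathfrak z(H_J)$, for $J\supset I$, is concentrated in weights in $\Gamma_I$ whose first coordinate is negative.

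*Proof.* Let $a=\min I\ge1$ be the size of the first block. Write $J=J_0\sqcup J_1$, where $J_1=J\cap\{0,\dots,a-1\}$. It suffices to treat each subcube on which $J_0$ is fixed.

Put $V=\mathbb Z[x^{\pm1},\partial]=V^+\oplus V^-$, where
$$V^+=\mathbb Z[x,\partial],\qquad V^-=x^{-1}\mathbb Z[x^{-1},\partial].$$
Write $\mathsf D^dV=(V^{\otimes d})^{S_d}$. For $J_1=\{c_1<\dots<c_r\}$, Theorem 3.5 identifies $H^*\mathfrak z(H_J)$ with
$$\mathsf D^{c_1}V^+\otimes\mathsf D^{c_2-c_1}V\otimes\cdots\otimes\mathsf D^{a-c_r}V,$$
tensored with a free abelian group that involves only the other blocks and does not depend on $J_1$. For $J_1=\emptyset$ the displayed factor is $\mathsf D^aV^+$. The maps in the cube are the inclusions.

So the total complex of this cube of groups is the part of tensor degree $a$ of a reduced cobar complex. The coalgebra is $\mathsf DV=\mathsf DV^+\otimes\mathsf DV^-$, and the comodule is $\mathsf DV^+$. The cohomology of the cobar complex is
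$$\mathrm{Cotor}_{\mathsf DV}(\mathsf DV^+,\mathbb Z)=\mathrm{Cotor}_{\mathsf DV^-}(\mathbb Z,\mathbb Z)=\textstyle\bigwedge V^-.$$
Since $x^{-1}$ and $\partial$ both have weight $-1$, the group $\bigwedge^aV^-$ lies in negative weights. The spectral sequence of the cube finishes the proof. ∎

**Theorem 6.2.** Every system on $\{I:0\in I\}$ extends to a system on all subsets, uniquely up to a contractible space of choices.

*Proof.* Adjoin the sets $I$ with $0\notin I$ one at a time, in order of decreasing size. The system already constructed gives, by regrading, a point of $\lim_{J\supsetneq I}D(I,J)$. Extensions to $I$ form the fibre over this point of
$$D(I,I)\to\lim_{J\supsetneq I}D(I,J).$$
This map is an equivalence by Lemma 6.1 and Corollary 4.2. ∎

Apply this to the system of Proposition 5.2, and put $C(n)=C_\emptyset$. This proves **Theorem B**.

We also need to compare different values of $n$. Let $R_N$ be the ring of symmetric polynomials in $N$ variables. Let $C'\subset C(N+n)$ have the objects $(N,\lambda)$ and the 1-morphisms generated by the $1_{(N)}\boxtimes Y$. It is a lift of $R_N\otimes H(n)$.

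**Proposition 6.3.** The 2-functor $\phi:R_N\otimes H(n)\to H(n)$ given by the augmentation of $R_N$ lifts to a 2-functor $C'\to C(n)$.

*Proof.* Define $C'_I\subset C_{I+N}(N+n)$ in the same way. It lifts $R_N\otimes H_I$. Grade it by $\Gamma_I$, counting the first $N$ variables with the first block. We construct compatible lifts $C'_I\to C_I$ of the augmentations $\phi_I$.

Suppose $0\in I$. Then $C'_I$ has an extra grading, by degree in the first $N$ variables. This grading is nonnegative on 2-morphisms between the generators $1_{(N)}\boxtimes Y$. So $C'_I$ projects onto its part of degree zero. By inverting the first $N$ variables and using Proposition 5.2, this part maps to $\mathrm{End}(1_{(N)})\otimes C_I$, where End is taken in $C_{\{0\}}(N)$.

Forget the extra grading, and compose with the $E_2$-maps
$$\mathrm{End}(1_{(N)})\to\mathrm{End}(1_{(1^N)})=\mathbb S[\mathbb Z^N]\to\mathbb S.$$
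To get the first map, consider the category generated by the split $s_{(N)}$. It is a bimodule over the module categories of the two rings, and is free of rank one over the second. The resulting functors $C'_I\to C_I$ lift $\phi_I$ and are natural in $I$.

Now extend to the other $I$ as in Theorem 6.2. By the Künneth formula, $\mathfrak z(\phi_J)=\mathrm{Hom}_{\mathbb Z}(\mathsf B,\mathfrak z(H_J))$, where $\mathsf B$ is the double bar construction of $R_N$. The weights of $\mathsf B$ are nonnegative. So Lemma 6.1 again shows that the total fibre vanishes in weight zero. ∎

## 7. The link invariant

### Evaluating closed webs

Let $n=kN$, $C=C(n)$ and $\omega=(N^k)$. Call a 1-morphism *null* if it factors through a composition with a part larger than $N$.

Let $\mathcal Q(\lambda,\mu)$ be the idempotent completion of the Verdier quotient of $K(C(\lambda,\mu))$ by the null 1-morphisms. Composition descends to $\mathcal Q$. Let $\overline H$ be the additive quotient of $H$ by the null 1-morphisms.

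The bar construction for a Verdier quotient shows that the quotient commutes with $\otimes\mathbb Z$. It also shows that mapping spectra in $\mathcal Q$ between 1-morphisms of $C$ are connective, with $\pi_0$ given by $\overline H$. Base change to $\pi_0$ gives an exact 2-functor
$$\tau:\mathcal Q\to K(\overline H).$$

**Proposition 7.1.** The graded $E_2$-ring $\mathcal E=\mathrm{End}_{\mathcal Q}(1_\omega)$ vanishes in negative weights, and is $\mathbb S$ in weight zero.

*Proof.* By connectivity, it suffices to prove the analogous statement over $\mathbb Z$.

A partition $\kappa\rhd\omega$ has a part larger than $N$. By Lemma 2.1(2), the null endomorphisms of $\omega$ are therefore generated by those factoring through some $\kappa$ with $\kappa^+\rhd\omega$.

In the centre $\mathcal Z$ of $\widehat H$, form the triangle $\Theta\to1\to\Pi$, where $\Theta$ is built from the $e_\kappa$ for partitions $\kappa\rhd\omega$, and $\Pi$ is right orthogonal to them.

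By (3.1), $\Theta_\omega$ is built from null 1-morphisms. By Lemma 3.2, $\Pi_\kappa=0$ whenever $\kappa^+\rhd\omega$. For such $\kappa$ and $\omega\xrightarrow{X}\kappa\xrightarrow{Y}\omega$, centrality gives
$$\mathrm{Hom}(YX,\Pi_\omega)=\mathrm{Hom}(X,\Pi_\kappa Y^R)=0.$$
So $\Pi_\omega$ is the localization of $1_\omega$, and $\mathcal E\otimes\mathbb Z=\mathrm{Hom}(1_\omega,\Pi_\omega)$. Shifted up by $\ell(\omega)$, this is the cone of
$$\mathrm{Hom}(e_\omega,\Theta)\to M(\omega)=\delta_\omega R^\omega.$$

The source is computed by a bar construction. Each term is a tensor product of one factor $M(\kappa)$, with $\kappa\rhd\omega$, and several factors from $\mathcal A$. By Lemmas 3.3 and 3.4, its weights are at least $\ell(\kappa)>\ell(\omega)$. So $\mathcal E\otimes\mathbb Z$ agrees with $R^\omega$ in weights $\le0$. ∎

Truncation to weight zero is therefore an $E_2$-map $\mathcal E\to\mathbb S$. By Lemma 2.1(3), the unit generates $\mathcal Q(\omega,\omega)$, which is thus $\mathrm{Perf}(\mathcal E)$. We obtain an exact monoidal functor to finite graded spectra,
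$$\mathrm{ev}(X)=\mathrm{Hom}_{\mathcal Q}(1_\omega,X)\otimes_{\mathcal E}\mathbb S.$$
It satisfies
$$\mathrm{ev}(X)\otimes\mathbb Z\simeq\tau X\otimes_{\pi_0\mathcal E}\mathbb Z. \tag{7.1}$$

### Diagrams

We recall the ladder description of $KR_N$ from [Ca] and, over $\mathbb Z$, from [QR, §4]. It takes place in categorified quantum $\mathfrak{gl}_m$ modulo the weights with an entry outside $[0,N]$. That quotient maps to $\overline H$ by (S3).

Put a diagram $D$ in Morse position and take $k$ large. A regular level gives a composition of $kN$. It consists of some $N$'s, followed by a 1 for each upward strand and an $N-1$ for each downward strand, in their order. The facts we use are these.

- Cups and caps are assigned 1-morphisms, adjoint to each other up to shift. Each crossing is assigned a shifted cone of a 2-morphism. Increasing $k$ adds an $N$-labelled strand on the left.
- Each Reidemeister move, and each elementary change of Morse position, gives a homotopy equivalence between the composites of the pieces involved.
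- Births, deaths and saddles give 2-morphisms between crossingless composites.
- The composite for $D$ is a complex of sums of shifts of $1_\omega$. Sending $1_\omega$ to $\mathbb Z$, and its endomorphisms of positive weight to 0, gives the complex computing $KR_N$.

Overall half-integral weight shifts are carried along formally.

Lift the pieces to $\mathcal Q$. Cups and caps are 1-morphisms of $C$. For a crossing, take the cone of the corresponding class in $\pi_0\mathrm{Hom}$. These lifts are well defined up to equivalence. Let $[D]\in\mathcal Q(\omega,\omega)$ be their composite.

**Definition.** $\mathcal X_N^j(D)$ is the Spanier–Whitehead dual of the part of $\mathrm{ev}[D]$ of weight $j/2$.

The next lemma is a standard property of weight complexes [Bo].

**Lemma 7.2.** Let $X\in\mathcal Q(\lambda,\mu)$ and $Y\in C(\lambda,\mu)$. Every equivalence $\tau Y\to\tau X$ lifts to an equivalence $Y\to X$.

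*Proof.* View $X$ as a perfect, hence bounded-below, module over a connective spectral category. Base change to $\pi_0$ preserves the lowest nonzero homotopy module. So $X$ is connective and $\pi_0X=\pi_0\tau X$. As $Y$ is representable, the map lifts. Its cone is killed by $\tau$, so it is zero for the same reason. ∎

### Proof of Theorem A(a)–(d)

*Independence of $k$.* Lift the pieces of $D$ to $K(C')$, with $C'$ as in Proposition 6.3. Their composite maps to $[D]$ for both $k$ and $k+1$.

Take the quotient of $K(C')$ by the $1_{(N)}\boxtimes Y$ with $Y$ null. Its endomorphism category at $(N,\omega)$ is $\mathrm{Perf}(\mathcal E')$, where $\mathcal E'$ has homology $R_N\otimes H_*\mathcal E$. So $\mathcal E'$ also has nonnegative weights and is $\mathbb S$ in weight zero.

The functors to the categories $\mathcal Q$ for $k$ and $k+1$ are base changes along graded ring maps out of $\mathcal E'$. Such maps commute with truncation to weight zero. Hence both evaluations equal $-\otimes_{\mathcal E'}\mathbb S$.

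*(a)* By Reidemeister II and Lemma 7.2, the lifted crossings are invertible in $\mathcal Q$.

Morse diagrams of isotopic links are related by the following moves: Reidemeister moves, cancelling a cup against a cap, sliding a crossing past an extremum, and exchanging the heights of distant pieces. In each move, one side has the form $PYP'$, where $P,P'$ are products of crossings and $Y$ is crossingless. Let $X$ be the other side. Lemma 7.2, applied to $P^{-1}XP'^{-1}$, lifts the given chain homotopy equivalence to $\mathcal Q$. Compose with the rest of the diagram and apply ev.

*(b)* This is (7.1).

*(c)* We have just lifted the maps for isotopies. The maps for births, deaths and saddles are classes in $\pi_0\mathrm{Hom}_{\mathcal Q}$, so they lift too.

*(d)* Stacking two diagrams gives their split union, and ev is monoidal. This proves the first statement.

The dual of $[D]$ is the composite of the adjoints of its pieces in reverse order. Up to a weight shift, this is $[D']$ for a diagram $D'$ of the reversed mirror. A monoidal functor preserves duals. The shift is zero, because the $\mathfrak{sl}_N$ polynomial is nonzero and passing to the reversed mirror inverts its variable. ∎

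## 8. Nontrivial Steenrod operations

Fix a prime $p<N$ and put $b=p+1\le N$. We find a nonzero $\mathcal P^1$ using the loop space of $U(b)$, and then transport it to a torus link.

**Step 1: an operation for braids.** Let $Y:\omega\to\lambda$ consist of $b$ nested cups, with the $b$ upward strands adjacent. Let $s_1,\dots,s_{b-1}$ be the simple reflections on these strands. In $K(C(o,o))$ put
$$T^{(m)}=(T_{s_1}\cdots T_{s_{b-1}})^m,\qquad V_m=\mathrm{Hom}(1,T^{(m)}).$$
The maps $1\to T_s$ make these into direct systems. Put $V=\operatorname{colim}V_m$.

Hogancamp [Ho, Theorems 1.2 and 1.3] shows over $\mathbb Z$ that $\operatorname{colim}T^{(m)}$ is the localization of $1$ that kills the $B_{s_i}$, and he computes its endomorphism ring. The first statement also holds over $\mathbb S$, by connectivity. His computation gives
$$H_*V=\mathbb Z[u_1,\dots,u_b]\otimes\mathbb Z[\text{the other variables }x_j].$$
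Here $u_i$ has weight $i$ and homological degree $2i-2$. The variables of the $b$ strands all act as $u_1$.

Invert all the variables. By Theorem 6.2 we are now computing in $\mathcal S_J$, where $U_J$ is the product of $U(b)$ and a torus.

For $sw>w$, the functor $\mathrm{Hom}(\Xi_s*\Delta_w,-)$ computes the vanishing cycles of the $!$-restriction to the union of the strata $w$ and $sw$. So a sheaf is right orthogonal to all $\Xi_s*X$ exactly when it is locally constant along the cosets of the $SU(2)$ attached to $s$. These subgroups and the torus generate $U_J$. Hence the sheaves that are orthogonal for every $s$ are the local systems.

The localization of $1$ is therefore the universal local system, and
$$V[x^{-1}]\simeq\Sigma^\infty_+\Omega U_J$$
as rings, up to passing to the opposite ring.

By Bott [Bt], $H_*(\Omega U(b);\mathbb F_p)=\mathbb F_p[\beta_0^{\pm1},\beta_1,\dots,\beta_p]$, where $\beta_i$ comes from $H_{2i}(\mathbb{CP}^p)$. The dual operation $\mathcal P^1_*$ is a derivation of this ring. It kills $\beta_i$ for $i<p$ and sends $\beta_p$ to $\beta_1$.

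Since $u_b$ is a polynomial generator of degree $2p$, it is a unit times $\beta_p$ plus a polynomial in the lower generators. So $\mathcal P^1_*u_b\ne0$ in $H_2(V;\mathbb F_p)$. This class has weight $b$. It does not involve the other variables, because $H_*(V;\mathbb F_p)$ embeds in the homology of the $\Gamma_J$-graded spectrum $V[x^{-1}]$.

Therefore, for all large $m$, there is a nonzero class
$$y\in H_2(V_m;\mathbb F_p)$$
of weight $b$ in the image of $\mathcal P^1_*$. It comes from the $b$-strand complex $\mathrm{Hom}_{H(b)}(1,T^{(m)})$.

**Step 2: closing the braid.** Put $Y'=s_\lambda Y$. The unit $1\to Y'^RY'$ gives a map of spectra
$$V_m\to\mathrm{ev}(Y'^RT^{(m)}Y'). \tag{8.1}$$
The split $s_\lambda$ does not involve the $b$ upward strands, so it commutes with $T^{(m)}$. By (S1), the target is a wedge of weight shifts of $\mathrm{ev}(Y^RT^{(m)}Y)$. Up to shifts, that spectrum is dual to $\mathcal X_N$ of $T(b,m)$ or of its mirror.

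On the $b$-strand complex, (8.1) maps into one summand. For each word $B$ in the $B_{s_i}$, it is given there by the closure map
$$\mathrm{cl}_B:\mathrm{Hom}_{H(b)}(1,B)\to\pi_0\mathrm{ev}(Y^RBY).$$
The target is the $\mathfrak{sl}_N$ state space of the closed web.

*The map $\mathrm{cl}_B$ is surjective.* Closure maps are defined for every endomorphism in $H(b)$. Sliding a web around the closure identifies the maps for $XX'$ and $X'X$. As in Lemma 3.2, this reduces the claim to the identities $1_\kappa$. For those the map is the surjection $R^\kappa\to\bigotimes_iH^*(\mathrm{Gr}(\kappa_i,N))$.

*Its kernel in low weights.* Let $t$ record weight. Let $\chi_b$ be the Markov trace on the Hecke algebra over $\mathbb Z[t]$, with values in $\mathbb Z[t,a]$, normalized by
$$\chi_0(1)=1,\qquad\chi_b(h)=(1-a)\chi_{b-1}(h),\qquad\chi_b(hB_{s_{b-1}})=(t-a)\chi_{b-1}(h)$$
for $h$ on $b-1$ strands. By Soergel's Hom formula and the MOY calculus [MOY], the source and target of $\mathrm{cl}_B$ have graded rank $\chi_b(B)/(1-t)^b$, evaluated at $a=0$ and at $a=t^N$ respectively.

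At $t=0$ the $B_s$ are idempotents satisfying the braid relations. So if $B$ uses $r$ distinct letters,
$$\chi_b(B)|_{t=0}=(-a)^r(1-a)^{b-r}.$$
Hence $\ker\mathrm{cl}_B$ vanishes in weights below $N$. In weight $N$ it has rank $b$ if $r=0$, rank 1 if $r=1$, and rank 0 if $r\ge2$.

The split injections $B_s\to B_s^{\,j}$, $f\otimes g\mapsto f\otimes1\otimes\cdots\otimes1\otimes g$, commute with the multiplication maps. They identify all the rank-one kernels for a given $s$. So in weight $N$ and positive degrees, the kernel complex is a sum, over $s$, of the chain complex of a simplex shifted up by one.

Thus the kernel complex has no mod $p$ homology in degree 2, in any weight $\le N$. All the complexes involved are free, so cl is injective on $H_2(-;\mathbb F_p)$ in these weights. Since $b\le N$, the image of $y$ under (8.1) is nonzero.

That image lies in the image of $\mathcal P^1_*$. So $\mathcal P^1\neq0$ for the torus link or its mirror, and by (d) for both. Taking $p=2$ shows that, for $N\ge3$ and large $m$, $\mathcal X_N(T(3,m))$ is not a wedge of Moore spectra.

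For $N=2$, the homology of the trefoil has a summand $\mathbb Z/2$, so some class $z$ has $\mathrm{Sq}^1z\ne0$. By (d) and the Cartan formula, $\mathrm{Sq}^2(z\otimes z)\ne0$ for the split union of two trefoils. This completes the proof of Theorem A. ∎
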